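\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{}[section]
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\II}{{\mathcal I}}
\title{The base locus of the kernel of the symmetric map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $C$ be a generic complex curve, embedded in $\PP^r$, $r\ge 8$, by a
generic complete linear series, special or not. We prove that $C$ is cut
out by quadrics as a scheme if and only if it lies on more than $r$
independent quadrics. When there are fewer quadrics, we describe their
intersection. In particular, it is a non-singular complete intersection if
there are at most $r-2$ of them.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a curve of genus $g$ embedded in $\PP^r$ by the complete linear
series of a line bundle $L$ of degree $d$. The quadrics containing $C$ form
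the kernel of the symmetric map
$$S^2(H^0(C,L))\rightarrow H^0(C,L^2).$$
Assume that $C$ is generic. Teixidor i Bigas \cite{T} proved that this
kernel vanishes for every $L$ with $d\le g+1$. For $L$ generic in
$W^r_d(C)$, its dimension is now known in every degree: it equals
$$m=\binom{r+2}{2}-(2d+1-g)$$
if this number is positive, and zero otherwise. This is the maximal rank
theorem for quadrics (\cite{B}, \cite{JP}; see \cite{L} for hypersurfaces
of any degree).

The number of quadrics does not tell us what they cut out. For the canonical
series, this is the subject of the theorem of Enriques, Babbage and Petri.
If $d\ge 2g+2$, the quadrics generate the ideal of $C$ (\cite{SD},
\cite{F}). Green and Lazarsfeld showed that they cut out $C$ as a scheme if
$d\ge 2g+2-2h^1(L)-\operatorname{Cliff}(C)$ and there are no trisecant lines
(see \cite{Lz}). On a generic curve, this last result reaches a genus of
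about $2r$, while quadrics exist up to a genus of about $r^2/2$.

The cases with few quadrics matter for the moduli space of curves. The five
quadrics through a generic curve of genus $14$ and degree $18$ in $\PP^6$
link it to a non-singular curve. The four quadrics through a generic curve
of genus $15$ and degree $19$ in $\PP^6$ meet in a non-singular surface.
These facts are used to prove that ${\mathcal M}_{14}$ is unirational
\cite{V}, that ${\mathcal M}_{15}$ is rationally connected \cite{BV} and
that ${\mathcal M}_{16}$ is uniruled \cite{FV}. For related questions about
a single quadric containing a generic curve, see \cite{K} and \cite{Li}.

Here we determine the intersection of the quadrics for every genus and
degree, as soon as $r\ge 8$. We work over the complex numbers and write
$$s=g-d+r,\qquad \rho=g-(r+1)s.$$

\begin{Thm}\label{main} {\bf Theorem}
Assume that $g\ge 2$, $r\ge 8$, $s\ge 0$, $\rho\ge 0$ and $m\ge 1$. Let $C$
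be a generic curve of genus $g$, embedded in $\PP^r$ by a generic
$L\in W^r_d(C)$. Let $Z$ be the scheme defined by the $m$ independent
quadrics that contain $C$.

1) If $m\ge r+1$, then $Z=C$.

2) If $m=r$, then $Z$ is the disjoint union of $C$ and
$2^r-(r-1)d+2g-2$ reduced points. This number is positive.

3) If $m=r-1$, then $Z$ is a nodal complete intersection $C\cup C'$, where
$C'$ is a non-singular curve of degree $2^{r-1}-d>0$.

4) If $m\le r-2$, then $Z$ is a non-singular complete intersection of
dimension $r-m$.

In particular, $C$ is an intersection of quadrics if and only if
$2d+1-g\le\binom{r+1}{2}$.
\end{Thm}

For instance, a generic non-special line bundle gives an intersection of
quadrics from degree $g+\sqrt{2g}+O(1)$ on. The bound of Green and
Lazarsfeld is $3g/2+O(1)$. The hypothesis $r\ge 8$ leaves out finitely many
triples $(g,r,d)$ with $r\ge 3$, which we do not treat. Unlike the theorem in
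\cite{T}, ours concerns the generic line bundle in $W^r_d(C)$. If $\rho=0$,
it applies to all of them.

The four cases come from one statement. Let $W$ be a vector space of
sections of a line bundle on some scheme, and let $X$ be a non-singular
locally closed subvariety. We say that $W$ is {\bf transverse} on $X$ if, at
every point $\xi\in X$ where all the elements of $W$ vanish, the map
$W\rightarrow T^*_\xi X$ given by differentiation in a local trivialisation
is injective. Equivalently, the scheme of common zeros of $W$ in $X$ is
either empty or non-singular of pure codimension $\dim W$.

\begin{Thm}\label{transverse} {\bf Theorem}
With the hypotheses of \ref{main}, let $P$ be the blow up of $\PP^r$ along
$C$ and $E$ the exceptional divisor. The $m$-dimensional space
$$H^0(\II_C(2))=H^0(P,\OO_P(2)(-E))$$
is transverse on $P$ and on $E$.
\end{Thm}

We specialise $C$ to a tetragonal curve $Y$ with the same values of $r$ and
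$s$, together with generic secant lines. Each line imposes one condition on
the quadrics through $Y$, and a base point is a linear combination of these
conditions. In section 2, we use the scroll containing $Y$ to rule out
combinations of few lines. In section 3, we differentiate a combination of
many lines and obtain transversality. In section 4, we deform the union to a
curve with generic moduli.

Attaching secant curves is the method of \cite{Se} and \cite{BE}, and
degenerations of this kind are used to count quadrics in \cite{B}. The
description of tetragonal curves on scrolls is that of \cite{Sc}. The use of
linear syzygies to control the fibers of a map given by quadrics follows
\cite{Vm}. The argument in section 3 is modelled on Terracini's lemma and the
trisecant lemma (see \cite{CC}).

\section{The case of at most $r-4$ secant lines}

We fix $g,r,d$ as in \ref{main}. Note that
$$m=\binom r2-g+2s\le \binom r2-(r-1)s .$$
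As $m\ge 1$, we have $s<r/2$. Write $f=r-2\ge 6$.

Let $\Sigma\subset\PP^r$ be a three-dimensional rational normal scroll of
type $(e_1,e_2,e_3)$, where $e_1+e_2+e_3=f$ and the $e_i$ differ by at most
one. Then $e_i\ge e=\lfloor f/3\rfloor\ge 2$. Denote by $H$ the hyperplane
class and by $R$ the class of a plane of the ruling. The class $H-eR$ is
base point free and $K_\Sigma=-3H+(f-2)R$.

Choose integers $a,b\ge 0$ with $a+b=f-1-s$ and $|a-b|\le 1$. Then
$a,b\le\lfloor f/2\rfloor\le 2e$, so $2H-aR$ and $2H-bR$ are base point
free. Let $Y$ be the intersection of generic divisors in these two classes.

\begin{Thm}\label{Y} {\bf Lemma}
1) The curve $Y$ is non-singular, irreducible, non-degenerate and linearly
normal. It has degree $d_Y=2r-2+2s$, genus $g_Y=r-2+3s$ and
$h^1(\OO_Y(1))=s$. No divisor in a class $H+cR$ contains $Y$.

2) One has $H^1(\II_Y(2))=H^1(\OO_Y(2))=0$. The quadrics containing $Y$
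generate $\II_{Y/\Sigma}(2)$.

3) If $s\ge 1$, the Petri map
$$H^0(\OO_Y(1))\otimes H^0(K_Y(-1))\rightarrow H^0(K_Y)$$
is surjective.
\end{Thm}

\begin{proof}
By Bertini's theorem, $Y$ is a non-singular curve. Its degree is
$4f-2(a+b)=2r-2+2s$. It meets a generic plane of the ruling in the four
points of intersection of two conics. These are not collinear, so no divisor
in $|H+cR|$ contains $Y$. The Koszul resolution of $\II=\II_{Y/\Sigma}$ is
$$0\rightarrow \OO(K_\Sigma-H-(s-1)R)\rightarrow
\OO(aR-2H)\oplus\OO(bR-2H)\rightarrow\II\rightarrow 0 .$$
The classes $cR-H$ and $cR-2H$ have no cohomology. With Serre duality, this
gives
\begin{align*}
H^1(\II)&=H^1(\OO(H+(s-1)R))^*=0,\\
H^i(\II(1))&=H^{2-i}(\OO((s-1)R))^*,\\
H^i(\II(2))&=H^i(\OO(aR))\oplus H^i(\OO(bR)).
\end{align*}
The first line shows that $Y$ is connected. The second shows that
$H^0(\OO_\Sigma(1))=H^0(\OO_Y(1))$ and $h^1(\OO_Y(1))=s$. The genus then
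follows from Riemann--Roch. The third line and the projective normality of
$\Sigma$ give 2).

By adjunction, $K_Y$ is the restriction of $H+(s-1)R$. If $s\ge 1$, the map
$$H^0(\OO(H))\otimes H^0(\OO((s-1)R))\rightarrow H^0(\OO(H+(s-1)R))$$
is onto. Its target has dimension $r+1+3(s-1)=g_Y$ and injects in
$H^0(K_Y)$. This proves 3).
\end{proof}

Write $\PP^r=\PP(U)$ for the space of lines in a vector space $U$. We use the
same letter for a point and for a vector representing it. Let
$F=H^0(\OO(H-R))^*$, a space of dimension $f$. Multiplication by a basis of
$H^0(\OO(R))$ gives two linear maps $A,B:U\rightarrow F$. The ideal of
$\Sigma$ is generated by the coordinates of
$$\psi(x)=Ax\wedge Bx\in\wedge^2F .$$
If $p\in\Sigma$ lies over a finite point $t_p$ of $\PP^1$, then $Ap=u_p$ and
$Bp=t_pu_p$, where $u_p$ represents the image of $p$ under $|H-R|$. For two
such points,
\begin{equation}\label{polar}
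\psi(\alpha p+\beta q)=\alpha\beta\,(t_q-t_p)\,u_p\wedge u_q .
\end{equation}
By \ref{Y}, the image of $Y$ spans $\PP(F)$. Hence the vectors $u_p$ at any
number of generic points of $Y$ are in linear general position.

Take generic points $p_1,q_1,\dots,p_n,q_n$ of $Y$. Let $\ell_i$ be the line
through $p_i$ and $q_i$. These lines are disjoint. By (\ref{polar}), the
scheme $\ell_i\cap\Sigma$ consists of the two reduced points $p_i,q_i$.
Therefore
$$Y_n=Y\cup\ell_1\cup\dots\cup\ell_n$$
is a nodal curve of degree $d_Y+n$ and arithmetic genus $g_Y+n$.

\begin{Thm}\label{grass} {\bf Lemma}
Assume that $n\le f-2$. The vectors $\omega_i=u_{p_i}\wedge u_{q_i}$ are
independent. Their span meets the Grassmannian
$G=G(2,F)\subset\PP(\wedge^2F)$ in the reduced scheme
$\{[\omega_1],\dots,[\omega_n]\}$.
\end{Thm}

\begin{proof}
Let $v_1,\dots,v_{2h}$ be vectors in linear general position in a space of
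dimension $k$. If all the $c_i$ are non-zero, then
$$\operatorname{rank}\Big(\sum_{i=1}^hc_i\,v_{2i-1}\wedge v_{2i}\Big)
\ge\min(2h,\,2k-2h).$$
This is clear if $2h\le k$. Otherwise, the tensor is the restriction of a
non-degenerate skew form on a space of dimension $2h$ to a subspace of
codimension $2h-k$. So its rank is at least $2h-2(2h-k)$.

Take first $k=f$ and $2\le h\le f-2$. We find that a combination involving
at least two of the $\omega_i$ has rank at least four. This proves the lemma
except for the scheme structure.

The tangent space to the cone over $G$ at $\omega_1$ is the kernel of
$$\wedge^2F\rightarrow\wedge^2(F/\langle u_{p_1},u_{q_1}\rangle).$$
The inequality with $k=f-2$ and $1\le h\le f-3$ shows that this kernel
contains no non-trivial combination of $\omega_2,\dots,\omega_n$. So the
intersection is reduced at $[\omega_1]$, and likewise at the other points.
\end{proof}

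\begin{Thm}\label{few} {\bf Proposition}
If $0\le n\le r-4$, then $\II_{Y_n}(2)$ is generated by global sections.
\end{Thm}

\begin{proof}
Write $\Lambda=\bigcup\ell_i$. Let ${\mathcal J}$ be the ideal sheaf
generated by the quadrics that contain $\Sigma\cup\Lambda$. By
(\ref{polar}), these are the compositions of $\psi$ with the linear forms
that vanish at all the $\omega_i$. We first prove that
${\mathcal J}=\II_\Sigma\cap\II_\Lambda$.

The blow up of $\PP^r$ along $\Sigma$ is the closure
$\Gamma\subset\PP^r\times G$ of the graph of $\psi$. The equations
$Ax\wedge\omega=Bx\wedge\omega=0$ hold on $\Gamma$. So the fiber of $\Gamma$
over $[\omega_i]$ is a subscheme of the linear space
$$\Pi_i=\{x\ :\ Ax,Bx\in\langle u_{p_i},u_{q_i}\rangle\},$$
which contains $\ell_i$.

Suppose that $\Pi_i$ contains a plane through $\ell_i$. On this plane,
$\psi$ is $\omega_i$ times a non-zero quadratic form. Hence $\Sigma$ contains
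a conic through $p_i$ and $q_i$. These points lie in different planes of the
ruling, so some component of the conic dominates $\PP^1$. As $H-2R$ is base
point free, this component has degree at least two. It is therefore the whole
conic, and it is contracted by $|H-2R|$. But $Y$ is not contracted, because
$(H-2R)\cdot Y=d_Y-8>0$. So the generic points $p_i,q_i$ have different
images, a contradiction.

Hence $\Pi_i=\ell_i$, and the fiber over $[\omega_i]$ is the strict transform
of $\ell_i$ with its reduced structure. By \ref{grass}, once the exceptional
divisor is removed, the generators of ${\mathcal J}$ cut out on $\Gamma$
exactly the reduced strict transform of $\Lambda$. This gives
${\mathcal J}=\II_\Sigma\cap\II_\Lambda$ outside $\Sigma$. By Nakayama's
lemma, it also gives the equality on $\Sigma-\Lambda$.

At a point of $\Sigma\cap\Lambda$, choose analytic coordinates
$y_1,\dots,y_{r-3},z_1,z_2,z_3$ in which $\Sigma$ is $y=0$ and $\Lambda$ is
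the $y_1$ axis. Then
$$\II_\Sigma\cap\II_\Lambda=(y_2,\dots,y_{r-3},\,y_1z_1,\,y_1z_2,\,y_1z_3).$$
Let $\varphi$ be a combination of these generators, and let $\alpha_i$,
$\beta_k$ be the values of its coefficients at the origin. In the chart
$y_i=y_1w_i$ of $\Gamma$, the function $\varphi/y_1$ has linear part
$\sum\alpha_iw_i+\sum\beta_kz_k$. As $\varphi$ runs over the generators of
${\mathcal J}$, these functions generate the ideal $(w,z)$ of the strict
transform. So their linear parts span all the linear forms in $w,z$.
Nakayama's lemma gives ${\mathcal J}=\II_\Sigma\cap\II_\Lambda$ at this point
too.

It follows that $\II_{Y_n}/{\mathcal J}$ is a subsheaf of $\II_{Y/\Sigma}$.
The $\omega_i$ are independent, so any quadric containing $Y$ can be made to
contain $\Lambda$ by adding a quadric containing $\Sigma$. By \ref{Y}, the
quadrics containing $Y_n$ then generate $\II_{Y/\Sigma}(2)$. Hence they
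generate $(\II_{Y_n}/{\mathcal J})(2)$. As they include the generators of
${\mathcal J}$, they generate $\II_{Y_n}(2)$.
\end{proof}

\section{The case of any number of secant lines}

Let $W=H^0(\II_Y(2))$ and $N=\dim W$. We identify a quadric $Q$ with its
symmetric bilinear form. For $p,q\in Y$, define $\sigma(p,q)\in W^*$ by
$$\sigma(p,q)(Q)=Q(p,q).$$
If $p\ne q$, a quadric of $W$ contains the line through $p$ and $q$ exactly
when $\sigma(p,q)$ vanishes on it. As $Y$ is non-degenerate, the vectors
$\sigma(p,q)$ span $W^*$. So, for $n\le N$, the vectors
$\sigma_i=\sigma(p_i,q_i)$ are independent and
$$h^0(\II_{Y_n}(2))=N-n .$$

Using local parameters on $Y$ and local liftings to $U$, define
$$T(p,q)=\langle\sigma,\ \partial_p\sigma,\ \partial_q\sigma\rangle
\subset W^* .$$
This space does not depend on the choices. Write $T_i=T(p_i,q_i)$.

\begin{Thm}\label{tangent} {\bf Lemma}
If $n\ge 4$, then $\dim(T_1+\dots+T_n)\ge\min(N,\,2n+4)$.
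\end{Thm}

\begin{proof}
Let $n=4$. Restriction to the quadrics containing $\Sigma$ gives a map
$W^*\rightarrow\wedge^2F$. By (\ref{polar}), the image of a generic $T(p,q)$
is
$$\langle u_p\wedge u_q,\ u'_p\wedge u_q,\ u_p\wedge u'_q\rangle .$$
It suffices to show that four generic spaces of this form span a space of
dimension $12$.

Let $z$ be a parameter at a generic point of $Y$. In a suitable basis of $F$,
the coordinates of $u$ are $z^i+O(z^{i+1})$, $0\le i<f$. Put $z=\epsilon x$,
rescale the basis and let $\epsilon$ tend to zero. By semicontinuity, we are
reduced to $u=(1,x,\dots,x^{f-1})$. The linear forms in $u(x)\wedge u(y)$ are
then the products of $x-y$ by the polynomials of degree at most $f-2$ in
$x+y$ and $xy$. So we must see that four generic double points impose
independent conditions on plane curves of degree $f-2\ge 4$.

It is enough to check this for quartics. A quartic singular at the four
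points either contains a given non-singular conic through them or meets it
nowhere else. It is therefore a quadratic form in the two generators of the
pencil of conics. These forms make up a space of dimension $3=15-12$, as
required.

We now use induction on $n$. Put $S=W^*/(T_1+\dots+T_n)$. The images of the
$\sigma(p,q)$ span $S$. If $\dim S\le 1$, then $T_{n+1}$ maps onto $S$. If
$\dim S\ge 2$, the rational map from $Y\times Y$ to $\PP(S)$ is not constant,
so its differential at a generic point is not zero. Then the image of
$T_{n+1}$ in $S$ has dimension at least two.
\end{proof}

Let $P_n$ be the blow up of $\PP^r$ along $Y_n$ and $E_n$ its exceptional
divisor. As $Y_n$ is a local complete intersection, a point of $P_n$ over
$x\in\PP^r$ is a one-dimensional quotient of the fiber of $\II_{Y_n}(2)$ at
$x$. The map $E_n\rightarrow Y_n$ is a $\PP^{r-2}$ bundle. The singular locus
of $P_n$ consists of one hyperplane in the fiber over each node (the local
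equations appear in the proof of \ref{open}). We call {\bf strata} the
following non-singular subvarieties, which cover $P_n$:

a) the complement of $E_n$;

b) the components of the part of $E_n$ over the non-singular points of $Y_n$;

c) the fibers of $E_n$ over the nodes;

d) the components of the singular locus of $P_n$.

\begin{Thm}\label{many} {\bf Proposition}
If $0\le n<N$, the space $H^0(\II_{Y_n}(2))$ is transverse on every stratum
of $P_n$.
\end{Thm}

\begin{proof}
Let $\xi$ be a common zero of these sections.

Assume first that $\xi$ does not lie over any of the lines. Near $\xi$, we
identify $P_n$ with the blow up $P_0$ along $Y$. The stratum through $\xi$ is
an open subset of $X$, where $X=P_0-E_0$ or $X=E_0$. Note that $X$ does not
depend on the lines and that $\dim X\le r$. Evaluation of sections in a local
trivialisation gives a map $\varepsilon$ from a neighborhood of $\xi$ in $X$
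to $W^*$. As $\xi$ is a common zero, there is a subset
$I\subset\{1,\dots,n\}$ such that
\begin{equation}\label{relation}
\varepsilon(\xi)=\sum_{i\in I}c_i\sigma_i,\qquad c_i\ne 0 .
\end{equation}
Then $\xi$ is already a common zero of the quadrics containing $Y$ and the
lines $\ell_i$, $i\in I$. By \ref{few}, $|I|\ge r-3$.

Let $B_I\subset(Y\times Y)^I$ be the open set where the $\sigma_i$ are
independent. Consider the set of pairs in $X\times B_I$ for which the
evaluation at the point of $X$ lies in the span of the $\sigma_i$, $i\in I$.
Partition it into finitely many non-singular varieties and apply generic
smoothness to their projections to $B_I$. As our lines are generic, every
tangent vector to $B_I$ at $(p_i,q_i)_{i\in I}$ lifts to a tangent vector to
this incidence set at the pair given by $\xi$. Only finitely many $X$ and $I$
occur, so one generic choice of lines serves for all of them and all $\xi$.

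Lift the vector that moves only $p_i$, and let $v\in T_\xi X$ be the
component of the lifting along $X$. Differentiating (\ref{relation}), we get
$$d\varepsilon(v)=c_i\,\partial_p\sigma(p_i,q_i)+\sum_{k\in I}c_k'\sigma_k .$$
The same can be done with $q_i$. As $c_i\ne 0$,
\begin{equation}\label{inclusion}
\sum_{i\in I}T_i\ \subset\ \langle\sigma_i:i\in I\rangle
+d\varepsilon(T_\xi X).
\end{equation}
The right hand side has dimension at most $|I|+r<2|I|+4$. By \ref{tangent},
the left hand side must be all of $W^*$. If $Q\in H^0(\II_{Y_n}(2))$ has zero
differential along $X$ at $\xi$, then the right hand side annihilates $Q$.
Hence $Q=0$.

Assume now that $\xi$ lies over one of the lines, say $\ell_1$. We keep
$\ell_1$ fixed and take the other lines generic with respect to it. Near
$\xi$, we identify $P_n$ with $P_1$. Let $X$ be any stratum containing $\xi$.
It lies over $\ell_1$, does not depend on the other lines and has dimension
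at most $r-1$. Evaluation now takes values in
$$H^0(\II_{Y_1}(2))^*=W^*/\langle\sigma_1\rangle .$$
In this quotient, we have a relation (\ref{relation}) with
$I\subset\{2,\dots,n\}$. By \ref{few}, applied to $\ell_1$ and the lines
indexed by $I$, we have $|I|\ge r-4\ge 4$. Differentiating as before gives
(\ref{inclusion}) in the quotient.

As $\sigma_1$ is generic, it lies in $\sum_{i\in I}T_i$ only if this sum is
$W^*$. So, by \ref{tangent}, the image of the sum in the quotient has
dimension at least $\min(N-1,\,2|I|+4)$. The right hand side of
(\ref{inclusion}) has dimension at most $|I|+r-1<2|I|+4$. Hence both sides
are the whole quotient, and we conclude as in the first case.

Transversality over $\ell_1$ is a constructible condition on the $2n$ points,
and we have shown that it holds on a dense set. It therefore holds on a dense
open set. Intersecting these sets for the $n$ lines finishes the proof.
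\end{proof}

\section{The generic curve and examples with $\rho=0$}

If $s\ge 1$, then $g\ge(r+1)s\ge r-2+3s=g_Y$. So $g<g_Y$ only if $s=0$ and
$g\le r-3$. In that case, $d=g+r\ge 2g+3$. Then $C$ is projectively normal
and its ideal is generated by quadrics (\cite{SD}, \cite{F}), so
\ref{transverse} holds because there are no common zeros. Until the end of
the proof of \ref{transverse}, we assume that
$$n=g-g_Y\ge 0 .$$
The curve $Y_n$ has genus $g$ and degree $d$. The exact sequences
$$0\rightarrow\bigoplus_i\OO_{\ell_i}(k-2)\rightarrow\OO_{Y_n}(k)
\rightarrow\OO_Y(k)\rightarrow 0$$
and \ref{Y} give $h^0(\OO_{Y_n}(1))=r+1$ and $h^0(\OO_{Y_n}(2))=2d+1-g$.
From \ref{Y} we also get $N=m+n$. Therefore
\begin{equation}\label{normal}
h^0(\II_{Y_n}(2))=m,\qquad H^1(\II_{Y_n}(2))=0 .
\end{equation}

The Petri map of $Y$ usually has a large kernel. The next result shows that
the secant lines make up for it.

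\begin{Thm}\label{smoothing} {\bf Proposition}
The curve $Y_n$ belongs to a flat family of linearly normal curves in $\PP^r$
over an irreducible base, whose non-singular members dominate
${\mathcal M}_g$.
\end{Thm}

\begin{proof}
We work with analytic germs. The stable model of $Y_n$ is the curve
$\overline Y$ obtained from $Y$ by identifying each $p_i$ with $q_i$. Let $D$
and $\overline D$ be the bases of the miniversal deformations of $Y_n$ and
$\overline Y$. They are non-singular, of dimensions $3g-3+n$ and $3g-3$. On
$D$ there are coordinates $x_i,y_i$ that smooth the nodes $p_i,q_i$, and
coordinates $z$ that deform the pointed curve $Y$. Stabilisation is the map
$$D\rightarrow\overline D,\qquad (x,y,z)\mapsto(x_1y_1,\dots,x_ny_n,z).$$
Let ${\mathcal P}$ be the germ at $\OO_{Y_n}(1)$ of the relative Picard space
over $D$. It is smooth over $D$, of relative dimension $g$. Let
${\mathcal W}\subset{\mathcal P}$ be the locus of line bundles with $r+1$
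sections. It is determinantal, so each of its components has dimension at
least $3g-3+n+\rho$.

We claim that the fiber of ${\mathcal W}$ over the origin of $\overline D$
has dimension at most $n+\rho$. It then follows that every component of
${\mathcal W}$ dominates $\overline D$. On such a component, the number of
sections is constant. So the embedding of $Y_n$ extends, and the proposition
is proved.

The claim is clear if $s=0$, so let $s\ge 1$. The fiber of $D$ over the
origin is the union of $2^n$ linear spaces. On each of them, $z=0$ and one of
$x_i,y_i$ vanishes for every $i$. The roles of $p_i$ and $q_i$ are symmetric,
so it suffices to treat the space $D'$ given by $y=z=0$.

The family over $D'$ can be described as follows. Blow up $Y\times D'$ along
the loci $\{p_i\}\times\{x_i=0\}$. Then glue the strict transform
$\widetilde p_i$ of $\{p_i\}\times D'$ to $\{q_i\}\times D'$. The line
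bundles near $\OO_{Y_n}(1)$ are obtained from $M(\sum\widetilde p_i)$, with
$M\in\operatorname{Pic}(Y)$ near $\OO_Y(1)$, by gluing with non-zero
constants $c_i$. Fix local parameters and local trivialisations of the
Poincar\'e bundle at the $p_i$ and $q_i$. If $\zeta$ is the parameter at
$p_i$, then $x_i/\zeta$ generates $\OO(\widetilde p_i)$ near
$\widetilde p_i$. So the space of sections of the glued bundle is
$$\Big\{\varphi\in H^0\big(Y,M({\textstyle\sum}p_i)\big)\ :\
\operatorname{res}_{p_i}\varphi=\lambda_i\varphi(q_i)\text{ for all }i\Big\},
\qquad\lambda_i=c_ix_i .$$
This is valid also when $x_i=0$, because values at $p_i$ and $q_i$ extend
uniquely to a section of $\OO_{\ell_i}(1)$.

Let ${\mathcal W}'\subset\operatorname{Pic}(Y)\times\CC^n$ be the germ at
$(\OO_Y(1),0)$ of the set of $(M,\lambda)$ for which this space has dimension
$r+1$. The part of ${\mathcal W}$ over $D'$ has dimension
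$n+\dim{\mathcal W}'$. It remains to see that $\dim{\mathcal W}'\le\rho$.

Let $(\eta,\dot\lambda)\in H^1(\OO_Y)\oplus\CC^n$ be tangent to
${\mathcal W}'$. Every $\varphi\in H^0(\OO_Y(1))$ extends to first order in
this direction. This means that $\eta\varphi\in H^1(\OO_Y(1))$ is cancelled
by the class of the polar parts with residues $\dot\lambda_i\varphi(q_i)$ at
the $p_i$. By Serre duality, and up to the sign of $\eta$, the vector
$(\eta,\dot\lambda)$ annihilates the image of
\begin{align*}
H^0(\OO_Y(1))\otimes H^0(K_Y(-1))&\rightarrow H^0(K_Y)\oplus\CC^n,\\
\varphi\otimes\tau&\mapsto\big(\varphi\tau,\ (\varphi(q_i)\tau(p_i))_i\big).
\end{align*}
By \ref{Y}, the kernel of the first component has dimension
$(r+1)s-g_Y=n-\rho\le n$. This kernel is a space of sections of a line bundle
on $Y\times Y$. None of its non-zero elements vanishes at the $n$ generic
points $(q_i,p_i)$. So the map is injective and
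$$\dim{\mathcal W}'\le g_Y+n-(r+1)s=\rho .$$
\end{proof}

\begin{Thm}\label{open} {\bf Lemma}
Let ${\mathcal C}\subset\PP^r\times\Delta$ be a flat family over a disc with
central fiber $Y_n$ and non-singular fibers $C_t$ for $t\ne 0$. Then the
conclusion of \ref{transverse} holds for $C_t$ if $t\ne 0$ is small.
\end{Thm}

\begin{proof}
By (\ref{normal}), a basis of $H^0(\II_{Y_n}(2))$ extends to a basis
$Q_1,\dots,Q_m$ of $H^0(\II_{C_t}(2))$ for small $t$. Let ${\mathcal X}$ be
the blow up of $\PP^r\times\Delta$ along ${\mathcal C}$ and ${\mathcal E}$
its exceptional divisor. The fibers of ${\mathcal X}\rightarrow\Delta$ are
the blow ups along the fibers of ${\mathcal C}$. This map is proper, so we
need only work near a common zero $\xi\in P_n$ of the $Q_i$.

If $\xi$ is a non-singular point of $P_n$, then
${\mathcal X}\rightarrow\Delta$ is smooth at $\xi$. By \ref{many}, the
differentials of the $Q_i$ are independent on a stratum through $\xi$. Hence
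they are independent on $P_n$ at $\xi$, and on the fibers of ${\mathcal X}$
at nearby points.

Near a node, there are coordinates in which ${\mathcal C}$ is given by
$$z_1=\dots=z_{r-2}=xy-h(t)=0,\qquad h(0)=0 .$$
The chart of ${\mathcal X}$ in which $xy-h(t)$ generates the ideal is smooth
over $\Delta$. The other charts are all like the one given by $z_i=z_1w_i$
for $2\le i\le r-2$ and
$$xy-h(t)=z_1w .$$
Here the singular locus of $P_n$ is $x=y=z_1=w=0$, and the $w_i$ are
coordinates on it. The vector fields $\partial/\partial w_i$ are tangent to
all the fibers of ${\mathcal X}\rightarrow\Delta$. If $\xi$ is singular, the
matrix $(\partial Q_k/\partial w_i)$ has rank $m$ at $\xi$, by \ref{many} for
the strata d). It then has rank $m$ near $\xi$. This proves transversality on
the blow up along $C_t$.

Now let $\xi\in E_n$. If $\xi$ lies over a non-singular point of $Y_n$, then
${\mathcal E}\rightarrow\Delta$ is smooth at $\xi$, and we argue as above
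with the strata b). If $\xi$ lies over a node, we use the strata c). The
differentials of the $Q_i$ along the fibers of the projective bundle
${\mathcal E}\rightarrow{\mathcal C}$ are independent at $\xi$, hence near
$\xi$. This proves transversality on the exceptional divisor.
\end{proof}

\begin{proof}[Proof of \ref{transverse}]
The curves whose Petri maps are all injective form a dense open subset of
${\mathcal M}_g$ \cite{G}. Over it, the family of linear series of degree $d$
and dimension $r$ is smooth. It is irreducible, by the connectedness theorem
of \cite{FL} if $\rho>0$ and by the transitivity of the monodromy \cite{EH}
if $\rho=0$. The series that are complete, very ample and satisfy the
conclusion of \ref{transverse} form an open subset of this family. By
\ref{smoothing} and \ref{open}, this subset is not empty.
\end{proof}

\begin{proof}[Proof of \ref{main}]
Let $\widetilde Z\subset P$ be the scheme of common zeros of the quadrics.
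By \ref{transverse}, each of $\widetilde Z$ and $\widetilde Z\cap E$ is empty
or non-singular of pure dimension $r-m$ and $r-1-m$ respectively. Outside
$E$, the scheme $\widetilde Z$ is identified with $Z-C$. For $x\in C$, let
$k(x)$ be the rank of the differentials of the $m$ quadrics at $x$. The fiber
of $\widetilde Z$ over $x$ is a linear space of dimension $r-2-k(x)$. It is
empty exactly when $Z=C$ near $x$.

1) If $m>r$, then $\widetilde Z$ is empty and $Z=C$.

2) If $m=r$, then $\widetilde Z$ is finite, reduced and disjoint from $E$.
Its degree is the top self-intersection of $\OO_P(2)(-E)$, namely
$$2^r-2rd+\deg N_{C/\PP^r}=2^r-(r-1)d+2g-2 .$$
Here $d=\binom r2+s<r^2/2$, so this number is larger than
$2^r-r^2(r-1)/2$. The latter is positive for $r\ge 8$.

3) If $m=r-1$, then $\widetilde Z\cap E$ is finite and reduced. So $Z$ is a
generically reduced complete intersection curve, and hence is reduced. Its
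degree $2^{r-1}$ is larger than $d=\binom r2+s+1$. The non-empty fibers of
$\widetilde Z\rightarrow\PP^r$ are reduced points. Therefore $\widetilde Z$
maps isomorphically onto a non-singular curve $C'$. The scheme
$C\cap C'\cong\widetilde Z\cap E$ is reduced, so $C\cup C'$ is nodal.

4) If $m\le r-2$, every fiber of $\widetilde Z\cap E\rightarrow C$ is
non-empty. The dimension of $\widetilde Z\cap E$ shows that $k(x)=m$ for
generic $x$. Suppose that $k(x)<m$ at some point. The fiber over $x$ would
have dimension at least $r-1-m$, so it would be a component of
$\widetilde Z\cap E$. It would meet the component that dominates $C$, and
$\widetilde Z\cap E$ would be singular. Hence $k(x)=m$ everywhere. So $Z$ is
non-singular of codimension $m$ along $C$, as it is outside $C$.
\end{proof}

\begin{Thm}\label{example} {\bf Example}
Let $r\ge 8$, $s\ge 1$ and let $C$ be a generic curve of genus $g=(r+1)s$.
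Embed $C$ by any one of its linear series of dimension $r$ and degree
$r(s+1)$. Then $C$ is an intersection of quadrics if and only if
$r\ge 2s+3$. If $r=2s+2$, the quadrics link $C$ to a non-singular curve. If
$r=2s+1$, they cut out a non-singular complete intersection of dimension
$s+1$.
\end{Thm}

\begin{proof}
Here $\rho=0$ and $m=(r-1)(r-2s)/2$. If $r>2s$, apply \ref{main}. If
$r\le 2s$, there are no quadrics, by the maximal rank theorem.
\end{proof}

{\bf Remark} The case $r=2s+2$ extends the linkage of \cite{V}, where $s=2$,
to every genus $s(2s+3)$ with $s\ge 3$.

\medskip

{\bf Remark} In the first part of \ref{main}, the quadrics need not generate
the homogeneous ideal. A generic curve of genus $30$ and degree $36$ in
$\PP^9$ is cut out as a scheme by its $12$ quadrics. Their multiples by
linear forms span a space of dimension at most $120$, while the curve lies on
at least $220-79=141$ independent cubics.

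\begin{thebibliography}{MM}

\bibitem[B]{B} E. Ballico, {\it Embeddings of general curves in projective
spaces: the range of the quadrics}, arXiv:1109.0476.

\bibitem[BE]{BE} E. Ballico, Ph. Ellia, {\it On the existence of curves with
maximal rank in $\PP^n$}, J. Reine Angew. Math. {\bf 397} (1989).

\bibitem[BV]{BV} A. Bruno, A. Verra, {\it ${\mathcal M}_{15}$ is rationally
connected}, in Projective varieties with unexpected properties, de Gruyter,
2005.

\bibitem[CC]{CC} L. Chiantini, C. Ciliberto, {\it Weakly defective
varieties}, Trans. Amer. Math. Soc. {\bf 354} (2002).

\bibitem[EH]{EH} D. Eisenbud, J. Harris, {\it Irreducibility and monodromy of
some families of linear series}, Ann. Sci. \'Ecole Norm. Sup. {\bf 20}
(1987).

\bibitem[F]{F} T. Fujita, {\it Defining equations for certain types of
polarized varieties}, in Complex analysis and algebraic geometry, Iwanami
Shoten, 1977.

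\bibitem[FL]{FL} W. Fulton, R. Lazarsfeld, {\it On the connectedness of
degeneracy loci and special divisors}, Acta Math. {\bf 146} (1981).

\bibitem[FV]{FV} G. Farkas, A. Verra, {\it The moduli space of curves of
genus 16 is uniruled}, arXiv:2610.12364.

\bibitem[G]{G} D. Gieseker, {\it Stable curves and special divisors: Petri's
conjecture}, Invent. Math. {\bf 66} (1982).

\bibitem[JP]{JP} D. Jensen, S. Payne, {\it Tropical independence II: The
maximal rank conjecture for quadrics}, Algebra Number Theory {\bf 10} (2016).

\bibitem[K]{K} \.I. Kad{\i}k\"oyl\"u, {\it Variety of singular quadrics
containing a projective curve}, arXiv:1604.04425.

\bibitem[L]{L} E. Larson, {\it The maximal rank conjecture},
arXiv:1711.04906.

\bibitem[Li]{Li} C. Lian, {\it General curves on smooth quadric
hypersurfaces}, arXiv:2611.23141.

\bibitem[Lz]{Lz} R. Lazarsfeld, {\it A sampling of vector bundle techniques
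in the study of linear series}, in Lectures on Riemann surfaces, World
Scientific, 1989.

\bibitem[SD]{SD} B. Saint-Donat, {\it Sur les \'equations d\'efinissant une
courbe alg\'ebrique}, C. R. Acad. Sci. Paris {\bf 274} (1972).

\bibitem[Sc]{Sc} F.-O. Schreyer, {\it Syzygies of canonical curves and
special linear series}, Math. Ann. {\bf 275} (1986).

\bibitem[Se]{Se} E. Sernesi, {\it On the existence of certain families of
curves}, Invent. Math. {\bf 75} (1984).

\bibitem[T]{T} M. Teixidor i Bigas, {\it Injectivity of the symmetric map for
line bundles}, arXiv:math/0309265.

\bibitem[V]{V} A. Verra, {\it The unirationality of the moduli spaces of
curves of genus 14 or lower}, Compositio Math. {\bf 141} (2005).

\bibitem[Vm]{Vm} P. Vermeire, {\it Some results on secant varieties leading
to a geometric flip construction}, Compositio Math. {\bf 125} (2001).

\end{thebibliography}

\end{document}
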